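\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\brk}[1]{\langle#1\rangle}
\newcommand{\cat}{\underline{\mathcal C}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\bx}{\mathbf x}
\newcommand{\Up}{\Upsilon}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}
\allowdisplaybreaks

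\title[Sharp late time tails of the catenoid]{Sharp late time tails of the catenoid for the hyperbolic vanishing mean curvature equation in $n\ge4$ spatial dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the late time behavior of small, compactly supported perturbations of the catenoid under the hyperbolic vanishing mean curvature equation in $\R^{1+(n+1)}$, for every $n\ge4$ and without symmetry. For $n=4$, Tang proved codimension-$1$ stability with the rates $\tau^{-2+\kappa}$ for the perturbation and $\tau^{-9/4+\kappa}$ for the derivatives of the modulation parameters. We improve these to $\tau^{-2}$ and $\tau^{-3}$, compute the leading terms, and show that both rates are optimal whenever the final velocity is nonzero. In general, the sharp rate for the perturbation is $t^{-(n-2)}$ for even $n$ and $t^{-(3n-1)/2}$ for odd $n$. The tail is an explicit function of the final velocity in the first case, and is cubic in the radiation field in the second. The proof does not use the earlier nonlinear stability theorems.
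\end{abstract}
\maketitle

\section{Introduction}
A timelike hypersurface $\cM\subset\R^{1+(n+1)}$, with position vector $X=(X^0,X',X^{n+1})$ and induced metric $g$, solves the hyperbolic vanishing mean curvature (HVMC) equation if
\begin{equation}\label{HVMC}
\Box_gX=0 .
\end{equation}
The Riemannian catenoid $\cat\subset\R^{n+1}$ gives the stationary solution $\cC=\R\times\cat$. It has one exponentially growing mode. Once that mode is removed, small perturbations converge to a boosted and translated catenoid. This paper finds the exact rate and form of the convergence.

We recall the main theorem of Tang \cite{T}, where $n=4$. Given parameters $\hat\xi(\tau),\hat\ell(\tau)\in\R^n$, let $\cC_\tau$ be the catenoid which has center $\hat\xi(\tau)$ at time $X^0=\tau$ and moves with constant velocity $\hat\ell(\tau)$. The leaf $\Sigma_\tau\subset\cC_\tau$ lies in $\{X^0=\tau\}$ near the neck, and stays within a bounded distance of the forward light cone of $(\tau,\hat\xi(\tau))$. The solution is written as a graph of height $\psi$ over $\bigcup_\tau\Sigma_\tau$, along a uniformly transversal vector field. For compactly supported data of size $\eps$ in a codimension-$1$ set, and a small $\kappa>0$, Tang obtains parameters with $\hat\xi(0)=\hat\ell(0)=0$ and
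\begin{equation}\label{Tang}
|\dot\wp|\ls\eps\brk\tau^{-\frac94+\kappa},\qquad \|\psi\|_{L^\infty(\Sigma_\tau)}\ls\eps\brk\tau^{-2+\kappa},\qquad \dot\wp:=(\dot{\hat\ell},\dot{\hat\xi}-\hat\ell).
\end{equation}

\begin{theorem}[A rough version]
Let $n\ge4$. Put $p=n-2$ if $n$ is even and $p=\frac{3n-1}2$ if $n$ is odd. Small compactly supported perturbations of the catenoid in a codimension-$1$ set converge to a boosted and translated catenoid. In the rest frame of the limit:
\begin{enumerate}[leftmargin=2em]
\item the perturbation decays like $t^{-p}$ in the interior of the light cone, and the acceleration of the neck decays like $t^{-p-1}$;
\item the leading terms are explicit, and are nonzero for suitable data.
\end{enumerate}
For $n=4$, the bounds \eqref{Tang} can be replaced by $|\dot\wp|\ls\eps\brk\tau^{-3}$ and $\|\psi\|_{L^\infty(\Sigma_\tau)}\ls\eps\brk\tau^{-2}$. Both are optimal whenever the final velocity is nonzero.
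\end{theorem}
The precise statements are Theorem~\ref{main} and Corollary~\ref{cor}. We do not treat $n=2,3$. For odd $n$ we prove that the rates are attained, but not that they are attained generically.

\subsection{Overall scheme and main difficulties}
\begin{enumerate}[wide=0pt,label=\arabic*.]
\item \textit{The final rest frame.} The final position and velocity are shooting parameters, along with the amplitude of the growing mode. In the final frame the neck moves only a short distance. We can therefore use one fixed catenoid and the standard time slices.
\item \textit{The scaling vector field.} We prove a weighted local energy estimate on the exact catenoid and commute it with scaling and rotations. It loses ordinary derivatives. These are recovered by interpolation with a high unweighted energy.
\item \textit{Weak asymptotics.} From far away, each end is the field of a point charge whose world line has a kink. In even dimensions the kink leaves a tail. In odd dimensions the strong Huygens principle removes this tail, and the cubic nonlinearity near the light cone takes over. We compute both effects by testing against backward free waves.
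\item \textit{Pointwise asymptotics.} Regularity under scaling turns the weak asymptotics into pointwise ones away from the neck and the light cone. An elliptic estimate and a transport estimate cover these two remaining zones.
\end{enumerate}

\subsection{Prior works}
The stability of the catenoid was first studied under symmetry, in \cite{KL,DKSW}. Without symmetry it was proved by L\"uhrmann--Oh--Shahshahani \cite{LOS} for $n\ge5$, by Oh--Shahshahani \cite{OS} for $n=3$, and by Tang \cite{T} for $n=4$. These works give upper bounds for the rate of convergence. We follow them in combining modulation, shooting and local energy decay. Our form of the shooting argument is that of \cite{CMM}.

The use of the scaling field together with local energy decay comes from \cite{MTT}, and Lemma~\ref{conormal} is in the spirit of \cite{KS}. The division into near, intermediate and wave zones is modeled on Luk--Oh \cite{LO}. So is the principle that tails in odd dimensions are read off at null infinity. A general theory of waves with trapping and zero energy bound states is developed in \cite{Hi}. The force that a point charge feels from its own tail in even space dimensions is known in physics; see \cite{HTF}.

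\subsection{Outline of this paper}
Section~\ref{S2} fixes the setting and states the results. Section~\ref{S3} contains the linear estimates and Section~\ref{S4} the equations. We construct the global solution in Section~\ref{S5} and compute its tails in Section~\ref{S6}. Section~\ref{S7} proves optimality and uniqueness.

\section{Setup of the problem}\label{S2}
Throughout, $m=\frac{n-1}2$, $\sigma=|\mathbb S^{n-1}|$, and $\Box=\p_t^2-\Delta_x$ on $\R^{1+n}$.

\subsection{The Riemannian catenoid}
We parametrize $\cat$ by $F(y)=(r(s)\omega,z(s))$, where $y=(s,\omega)\in\R\times\mathbb S^{n-1}$ and
\[
r''=(n-1)r^{1-2n},\quad z'=r^{1-n},\quad r(0)=1,\quad r'(0)=z(0)=0 .
\]
Then $r'^2=1-r^{2-2n}$, the metric is $ds^2+r^2d\omega^2$, and the unit normal is $\nu=(r^{1-n}\omega,-r')$. Put $x=r\omega$ and $z_\infty=z(+\infty)$. Each end $\{\pm s>0,\ r\ge2\}$ is identified with $\{|x|\ge2\}\subset\R^n$. On it,
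\[
z=\pm(z_\infty-Q(x)),\qquad Q(x)=\int_{|x|}^\infty(\varrho^{2n-2}-1)^{-1/2}\,d\varrho .
\]
We write $\cS^j$ for the smooth functions whose $k$th derivatives are $O(r^{j-k})$ for all $k$.

Fix a vector field $N$ along $\cat$, equivariant under the symmetries of $\cat$, such that $h:=N\cdot\nu>0$ and $N=\mp e_{n+1}$ on the ends. The \emph{graph} of $w(t,y)$ is the hypersurface $(t,F+wN)$. Its linearized equation is $\cP w=0$, where
\[
\cP=\p_t^2-\cL,\qquad \cL=h^{-1}\big(\Delta_{\cat}+n(n-1)r^{-2n}\big)h .
\]
The operator $\cL$ is self-adjoint for the measure $dV=h^2d\mathrm{vol}$, which defines $\brk{\cdot,\cdot}$. On the ends $\cL=\Delta_x+\cS^{2-2n}\nabla^2+\cS^{1-2n}\nabla$. By \cite[Theorem 2.1]{TZ} the catenoid has index one. Thus $\cL$ has exactly one positive eigenvalue $\mu^2$, $\mu>0$. Its normalized eigenfunction $\varphi$ is positive, radial and exponentially decaying, and $\cL\le0$ on $\varphi^\perp$.

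Translations and dilations give the following elements of $\ker\cL$:
\[
\zeta_j=\frac{r^{1-n}\omega_j}{h}\quad(1\le j\le n),\qquad Y_\pm=\frac1{2h}\Big(\frac{zr'-r^{2-n}}{z_\infty}\pm r'\Big).
\]
Modulo $\cS^{2-n}$, $Y_\pm$ equals $1$ on the end $\pm$ and $0$ on the other end. Since $z'=r^{1-n}$,
\[
\brk{\zeta_i,\zeta_j}=\mathfrak M\delta_{ij},\qquad \mathfrak M=2\sigma z_\infty/n .
\]
Let $Z_j$ be $\zeta_j$ times a radial cutoff supported in $\{r\le2\}$, normalized by $\brk{\zeta_i,Z_j}=\delta_{ij}$. Let $\varphi_c\ne0$ be $\varphi$ times a nonnegative radial cutoff with the same support.

\subsection{Modulation and frames}
For small $\xi\in\R^n$, the translate $\cat+(\xi,0)$ is the graph of a function $q_\xi$. On the ends $q_\xi=Q(x-\xi)-Q(x)$. Put $\zeta^\xi=\nabla_\xi q_\xi$, so that $\zeta^0=\zeta$. By the inverse function theorem, every small $w$ has a unique decomposition
\begin{equation}\label{decomp}
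w=q_{\xi(t)}+\phi,\qquad\brk{\phi,Z}=0,
\end{equation}
in which $\xi$ is small and is a smooth function of $\brk{w,Z}$.

For small $x_0,\ell\in\R^n$, we define inertial coordinates $(t,x,X^{n+1})$ by
\begin{equation}\label{frame}
(X^0,X')=\Pi(t,x):=\big(\gamma(t+\ell\cdot x),\ x_0+x+(\gamma-1)P_\ell x+\gamma t\ell\big).
\end{equation}
Here $\gamma=(1-|\ell|^2)^{-1/2}$ and $P_\ell$ is the orthogonal projection onto $\R\ell$. We write $\bx=(t,x)$, $u=t-r$ and $\varsigma=\sqrt{t^2-r^2}$.

The symbol $\p$ stands for $\p_t$ or a member of a fixed finite family spanning $T\cat$, each member being $\p_{x^i}$ or $0$ for $r\ge 2$. Let $\Lambda$ be a radial vector field equal to $r\p_r$ on the ends, and let $S=t\p_t+\Lambda$. The symbol $\Gamma$ stands for $S$ or a rotation field $\Omega$.

\subsection{Precise statement of the main theorem}
Given $\psi_0,\psi_1$ and $b\in\R$, let $\cM_b$ be the solution of \eqref{HVMC} whose graph function in the original coordinates has Cauchy data $(\psi_0+b\varphi_c,\ \psi_1+\mu b\varphi_c)$ at $X^0=0$. Its \emph{waist} at time $\tau$ is $\cM_b\cap\{X^0=\tau,\ X^{n+1}=0\}$. Put
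\[
(p,p')=(n-2,\ n-1)\ \text{ for even }n,\qquad (p,p')=\big(\tfrac{3n-1}2,\ \tfrac{3n-1}2+\tfrac1{12}\big)\ \text{ for odd }n .
\]

\begin{theorem}\label{main}
Let $n\ge4$ and $R\ge2$. There are $M,t_0,\eps_0>0$ with the following property. Suppose $\psi_0,\psi_1\in C^\infty(\cat)$ are supported in $\{r\le R\}$ and $\|\psi_0\|_{H^M}+\|\psi_1\|_{H^{M-1}}\le\eps\le\eps_0$. Then there are $b,x_0,\ell=O(\eps)$ such that $\cM_b$ exists for all $X^0\ge0$. In the coordinates \eqref{frame} and for $t\ge t_0$, it is the graph of a function \eqref{decomp} with the following properties.
\begin{enumerate}[leftmargin=2em,label=\textup{(\alph*)}]
\item \textup{(Decay.)}
\begin{equation}\label{decay}
|\phi|\ls\eps t^{-m}\brk u^{m-p}\quad(u\ge0),\qquad|\xi|+t|\dot\xi|+t^2|\ddot\xi|\ls\eps t^{1-p}.
\end{equation}
\item \textup{(Tails.)} There are free waves $\Psi_\pm$ in $\{t>|x|\}$, homogeneous of degree $-p$, such that
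\begin{gather}
\Big|\phi-\sum_\pm Y_\pm\Psi_\pm(t,x)\Big|\ls\eps t^{-m}u^{m-p'}\quad(u\ge2),\label{tail}\\
\ddot\xi=\frac n{2z_\infty}\sum_\pm\nabla\Psi_\pm(t,0)+O(\eps t^{-p'-1}).\label{force}
\end{gather}
For even $n$, with $c_n=\sqrt\pi\big/\big(\Gamma(\frac n2)\Gamma(\frac{3-n}2)\big)$ and $X^0=\gamma(t+\ell\cdot x)$,
\begin{equation}\label{even}
\Psi_\pm=c_n\int_0^\infty\Big[(\varsigma^2+2\varrho X^0+\varrho^2)^{-m}-(\varsigma^2+2\varrho t+\varrho^2)^{-m}\Big]d\varrho .
\end{equation}
For odd $n$, the radiation fields $\Phi_\pm(u,\omega)=\lim_{r\to\infty}r^mw(u+r,r\omega)$ of the two ends exist, and
\begin{equation}\label{odd}
\Psi_\pm=\frac{(-2/\pi)^m(2m)!}{(m-1)!\,\varsigma^{2n}}\int_{\mathbb S^{n-1}}(t-x\cdot\omega)^{m+1}\int_\R\Phi_\pm(\p_u\Phi_\pm)^2\,du\,d\omega .
\end{equation}
\item \textup{(Optimality.)} We have $\ell=\mathfrak M^{-1}\brk{\psi_1,\zeta}+O(\eps^2)$. For even $n$, the leading terms in \eqref{tail} and \eqref{force} are nonzero if and only if $\ell\ne0$. For odd $n$ and $R$ large, they are nonzero for some arbitrarily small data.
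\item \textup{(Uniqueness of $b$.)} If $b'\ne b$ and $|b'|\le\eps_0$, then at some time the waist of $\cM_{b'}$ has Hausdorff distance at least $c$ from every unit sphere. Here $c>0$ depends only on $n$ and $R$.
\end{enumerate}
\end{theorem}

For $n=4$ the integral \eqref{even} is elementary, and the theorem gives
\begin{equation}\label{n4}
\Psi_\pm=\frac1{2\varsigma}\Big(\frac1{t+\varsigma}-\frac1{X^0+\varsigma}\Big),\qquad \xi(t)=\frac{\gamma}{z_\infty(1+\gamma)^2}\,\frac\ell t+O(\eps t^{-2}).
\end{equation}

\begin{corollary}\label{cor}
Let $n=4$. In the parametrization of \cite{T}, the parameters of $\cM_b$ can be chosen so that $\hat\xi(0)=\hat\ell(0)=0$ and
\[
\dot{\hat\xi}=\hat\ell,\qquad|\dot{\hat\ell}|\ls\eps\brk\tau^{-3},\qquad\|\psi\|_{L^\infty(\Sigma_\tau)}\ls\eps\brk\tau^{-2}.
\]
If $\ell\neq0$, then every choice of parameters obeying \eqref{Tang} has
\[
\liminf_{\tau\to\infty}\tau^2\|\psi\|_{L^\infty(\Sigma_\tau)}>0,\qquad\limsup_{\tau\to\infty}\tau^3|\dot\wp|>0 .
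\]
\end{corollary}
The waist of a solution obeying \eqref{Tang} stays $O(\eps)$-close to unit spheres. By (d), these results therefore apply to the solutions constructed in \cite{T}, as long as their data are small in $H^M\times H^{M-1}$.

\section{Analysis on the catenoid}\label{S3}
\subsection{Elliptic estimates}
\begin{lemma}\label{kernel}
If $\cL v=0$ and $v\to0$ on both ends, then $v\in\operatorname{span}\{\zeta_j\}$.
\end{lemma}
\begin{proof}
This is known (see \cite[Section 3.2]{T}), and we give a short proof. Expand $hv$ in spherical harmonics. The radial solutions of $\cL v=0$ are spanned by $Y_\pm$, and none of them decays on both ends. A decaying coefficient $f$ of degree $l\ge1$ is $O(r^{2-n-l})$, and $k=r^{n-1}f$ solves $(r^{1-n}k')'=(l-1)(l+n-1)r^{-1-n}k$. Multiplying by $k$ and integrating shows that $k$ is constant, and that $k=0$ if $l\ge2$.
\end{proof}

\begin{lemma}\label{elliptic}
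Uniformly for all large $\varrho$,
\[
\sup_{r\le\varrho}|v|\ls\sup_{r=\varrho}|v|+|\brk{v,Z}|+\int_{r\le\varrho}r\sup_\omega|\cL v|\,ds .
\]
\end{lemma}
\begin{proof}
For an even function $k(s)\ge0$, put $B_k(s)=\int_{|s|}^\infty r(s_1)^{1-n}\int_0^{s_1}r^{n-1}k\,ds_2\,ds_1$. Then $\Delta_{\cat}B_k=-k$ and $0\le B_k\ls\int rk\,ds$. If this integral is finite, $B_k\to0$ at infinity.

Suppose that $\varrho_j\to\infty$, that $\sup|v_j|=1$, and that the right-hand sides tend to $0$. Write $hv_j=v_j'+v_j''$, where $\Delta_{\cat}v_j'=h\cL v_j$ and $v_j''=0$ on $\{r=\varrho_j\}$. The maximum principle gives $v_j'\to0$ uniformly. Since $\Delta_{\cat}v_j''=-n(n-1)r^{-2n}hv_j$, it also gives $|v_j''|\ls B_{r^{-2n}}$, and $v_j''$ is locally bounded in $C^1$. So a subsequence of $v_j$ converges to a nonzero element of $\ker\cL$ which decays and is orthogonal to $Z$. This contradicts Lemma~\ref{kernel}.
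\end{proof}

\subsection{Local energy decay}
Write $\|f\|_+=\|r^{7/8}f\|_{L^2}$, $\|v\|_-=\|r^{-5/4}v\|_{L^2}$ and $v^\natural=v-\brk{v,Z}\cdot\zeta$. Note that $\|\zeta\|_+<\infty$, because $n\ge4$.

We use two classical facts on $\R^n$. The first is the local energy estimate \cite{MS}: for $\delta>0$ and zero Cauchy data,
\begin{equation}\label{flat}
\|\p v\|_{L^\infty L^2}+\|\brk x^{-\frac32-\delta}v\|_{L^2L^2}\ls\|\brk x^{\frac12+\delta}\Box v\|_{L^2L^2}.
\end{equation}
By Plancherel, duality and interpolation, it implies that $\brk x^{-6/5}(\Delta+\lambda^2)^{-1}\brk x^{-7/8}$ is bounded on $L^2$, uniformly for $\operatorname{Im}\lambda>0$. The second is the limiting absorption principle \cite{Ag,IS}. It says that this operator extends continuously to real $\lambda\ne0$, and that $v=(\Delta+(\lambda+i0)^2)^{-1}f$ with $\brk x^{7/8}f\in L^2$ satisfies $\brk x^{-1/8}(\p_r-i\lambda)v\in L^2$.

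\begin{lemma}\label{resolvent}
If $\operatorname{Im}\lambda>0$ is small enough, then $\|((\cL+\lambda^2)^{-1}f)^\natural\|_-\ls\|f\|_+$, uniformly in $\lambda$.
\end{lemma}
\begin{proof}
\step{Step 1: High frequencies.} Let $\lambda^2=E+i\delta$ with $E$ large. Project to a spherical harmonic and multiply by $r^mh$. The equation becomes
\[
g''+(E-Ar^{-2})g=\tilde f:=f-m(3m+1)r^{-2n}g-i\delta g
\]
in $L^2(\R,ds)$, with a constant $A\ge m(m-1)>0$. For a real weight $k(s)$,
\begin{equation}\label{lagr}
\int k(E-Ar^{-2})|g|^2=\int k|g'|^2-\tfrac12k''|g|^2+k\operatorname{Re}(\tilde f\bar g).
\end{equation}
Let $\beta$ be odd with $\beta'=r^{-7/4}$. Integrate the derivative of $\beta\big(|g'|^2+(E-Ar^{-2})|g|^2\big)$ and use \eqref{lagr} with $k=\beta'$. This gives
\[
\int2\beta'|g'|^2+2A\beta r'r^{-3}|g|^2=\int\tfrac12\beta'''|g|^2-\operatorname{Re}\big(\tilde f\,(\beta'\bar g+2\beta\bar g')\big).
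\]
Put $\|g\|_*=\|r^{-7/8}g\|_{L^2}$. Pairing the equation with $g$ gives $|\delta|\|g\|_{L^2}^2\le\|f\|_+\|g\|_*$ and $\|g'\|^2_{L^2}\le2E\|g\|_{L^2}^2+\|f\|_+\|g\|_*$. As $|\delta|\le E$, it follows that $|\delta|\|g\|_{L^2}\|g'\|_{L^2}\ls\sqrt E\|f\|_+\|g\|_*$. Now use \eqref{lagr} with $k=r'^2r^{-7/4}$, noting that $r'^2\ls\beta r'$. We obtain, uniformly in $A$,
\[
\|g'\|_*^2+E\|r'g\|_*^2\ls\|g\|_*^2+\|f\|_+^2+\sqrt E\,\|f\|_+\|g\|_* .
\]
The only zero of $r'$ is the simple zero at $s=0$. By the uncertainty principle, the left side therefore controls $\sqrt E\|g\|_*^2$. Hence $\|g\|_*\ls\|f\|_+$, and we sum over the harmonics.

\step{Step 2: Bounded frequencies.} If the lemma fails, there are $\lambda_j\to\lambda\in\R$ and $v_j\in H^2$ with
\[
(\cL+\lambda_j^2)v_j=f_j+c_j\cdot\zeta,\qquad\brk{v_j,Z}=0,\qquad\|v_j\|_-=1,\qquad\|f_j\|_+\to0 .
\]
Pairing with $Z$ bounds $c_j$, and elliptic regularity bounds $\|\nabla^{\le2}v_j\|_-$. If $\chi$ cuts off to an end, then $\|(\Delta_x+\lambda_j^2)(\chi v_j)\|_+\ls1$, so $r^{-6/5}v_j$ is bounded in $L^2$. Thus a subsequence converges in $\|\cdot\|_-$ to some $v\neq0$, with $\brk{v,Z}=0$ and $(\cL+\lambda^2)v=c\cdot\zeta$.

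Suppose $\lambda=0$. Pair the equation with $\zeta$ cut off at $r\sim\varrho$. The commutator term is $O(\varrho^{1/4-n/2})$, so $c=0$. Interior estimates give $|v|\ls r^{5/4-n/2}$, and Lemma~\ref{kernel} gives $v=0$, a contradiction.

Suppose $\lambda\ne0$. Then $v-\lambda^{-2}c\cdot\zeta$ solves the homogeneous equation and satisfies the radiation condition. Each of its components $g$ solves an ODE with a real integrable potential, so $g=A_\pm e^{i\lambda|s|}+o(1)$ as $s\to\pm\infty$, and likewise for $g'$. Since $\operatorname{Im}(\bar gg')$ is constant, $A_\pm=0$ and $g=0$. Then $\brk{v,Z}=0$ forces $v=0$, again a contradiction.
\end{proof}

Fix an integer $J$. On a time interval $[t_0,T]$ define
\begin{gather*}
\|v\|_{\pm,k}=\sum_{|\beta|\le k,\,|\alpha|\le J}\big\|\,\|\p^\beta\Gamma^\alpha v\|_\pm\big\|_{L^2_t},\qquad \|c\|_k=\sum_{i\le k,\,j\le J}\|\p_t^i(t\p_t)^jc\|_{L^2_t},\\
\cX_k[v,c]=\|v\|_{-,k}+\|c\|_k+\sum_{|\beta|\le k,\,|\alpha|\le J}\|\p\p^\beta\Gamma^\alpha v\|_{L^\infty L^2}.
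\end{gather*}

\begin{proposition}\label{ILED}
There is $k=k(J)$ with the following property. Suppose that $v$ vanishes near $t=t_0$, that $\brk{v,Z}=0$, and that $\cP v+c(t)\cdot\zeta=f$. If the norms $\cX_j[v,c]$ are finite, then uniformly in $T$,
\[
\cX_0[v,c]\ls\|f\|_{+,k}+\|\brk{v,\varphi}\|_k .
\]
\end{proposition}
\begin{proof}
First drop the condition $\brk{v,Z}=0$. Let $\tilde v$ be the forward solution of $\cP\tilde v=1_{[t_0,T]}(f-\brk{f,\varphi}\varphi)$. It grows at most polynomially. By uniqueness, $v-\tilde v$ takes values in the span of $\varphi$ and the $\zeta_j$, so $v=\tilde v^\natural+\brk{v,Z}\cdot\zeta+\brk{v,\varphi}\varphi$. Apply the Fourier--Laplace transform and Lemma~\ref{resolvent} to $\tilde v$, and let $\operatorname{Im}\lambda\to0$. This gives
\begin{equation}\label{base}
\int_{t_0}^T\|v\|_-^2\,dt\ls\int_{t_0}^T\|f\|_+^2+|\brk{v,Z}|^2+|\brk{v,\varphi}|^2\,dt .
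\end{equation}

We now commute. The fields $\p_t$ and $\Omega$ commute with $\cP$, and $\Omega$ preserves the spans of the $\zeta_j$ and of the $Z_j$. Next,
\[
\cP S^j=(S+2)^j\cP+\sum_{i<j}V_{ij}S^i,
\]
where the $V_{ij}$ are second order operators with coefficients in $\cS^{2-2n}$. Also, $(S+2)^j(c\cdot\zeta)$ equals $((t\p_t)^jc)\cdot\zeta$ plus terms $((t\p_t)^ic)\,\cS^{1-n}$ with $i<j$, and $c=\brk{f,Z}+\brk{v,\cL Z}$. Finally, for a Schwartz function $g$, writing $t\p_t=S-\Lambda$ and integrating by parts gives
\[
(t\p_t)^j\brk{v,g}=\brk{S^jv,g}+\sum_{i<j}\brk{S^iv,g_{ij}}
\]
with Schwartz functions $g_{ij}$.

So when \eqref{base} is applied to $\p_t^lS^j\Omega^\alpha v$, its right side involves only $f$, $\brk{v,\varphi}$, and derivatives $\p^\beta S^i\Omega^{\alpha'}v$ with $i<j$, $|\alpha'|\le|\alpha|$ and $|\beta|\le l+2$. Spatial derivatives are bounded by time derivatives through the commuted equation and elliptic estimates on unit balls. Induction on $j$ now bounds $\|v\|_{-,2}+\|c\|_0$, with a loss of derivatives that depends only on $J$. The energy bound follows from \eqref{flat} on the ends, and from the Sobolev inequality in $t$ near the neck.
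\end{proof}

\section{Derivation of the equations for $\phi$ and $\xi$}\label{S4}
Let $\mathscr L(y,w,\p w)$ be minus the area density of the graph of $w$ with respect to $dt\,dV$. Equation \eqref{HVMC} is its Euler--Lagrange equation. On the ends $\mathscr L$ does not depend on $w$ itself, and $U=Q+w$ solves
\begin{equation}\label{ends}
\Box U=-\frac{B(U,B(U,U))}{2(1+B(U,U))},\qquad B(f,g)=-f_tg_t+\nabla f\cdot\nabla g .
\end{equation}
The function $\mathscr L$ is even in $w_t$. Hence the linearization at the static solution $q_\xi$ has the form $k_\xi\p_t^2-\cL_\xi$. Here $\cL_\xi$ is symmetric, $\cL_\xi\zeta^\xi=0$, $k_0=1$ and $\cL_0=\cL$.

Let $\chi_0$ be a compactly supported radial cutoff equal to $1$ for $r\le5$, and collect the small quantities in the vector
\[
\Up=(\chi_0\phi,\ \p\phi,\ \p^2\phi,\ r^{1-n}\dot\xi,\ r^{1-n}\ddot\xi).
\]
Taylor expansion of the equation at $q_\xi$, with $\xi$ frozen, gives
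\begin{equation}\label{eqR}
k_\xi(\phi_{tt}+\ddot\xi\cdot\zeta^\xi)-\cL_\xi\phi=\cR,\qquad \cR=r^{-n}\{\dot\xi\dot\xi\}+r^{1-n}\{\Up\Up\}+\{\Up\Up\Up\}.
\end{equation}
Braces denote finite sums of products of the indicated components. The coefficients are smooth in $(y,\xi,\dot\xi,\ddot\xi,\Up)$ and of class $\cS^0$ in $y$. The weights come from \eqref{ends}, whose nonlinearity is cubic, and from $\nabla Q\in\cS^{1-n}$. Expanding also in $\xi$, we get
\begin{equation}\label{eqN}
\cP\phi+\ddot\xi\cdot\zeta=\cN,\qquad\cN=\cR+r^{2-2n}\{\xi\Up\}+r^{-n}\{\xi\ddot\xi\}.
\end{equation}
The amplitudes $a_\pm=\brk{\phi_t\pm\mu\phi,\varphi}$ therefore satisfy
\begin{equation}\label{eqa}
\dot a_\pm=\pm\mu a_\pm+\brk{\cN,\varphi}.
\end{equation}

Let $\chi_t$ be a smooth function of $r/t$, equal to $1$ for $r\le t/4$ and to $0$ for $r\ge t/2$. Pairing \eqref{eqR} with $\chi_t\zeta^\xi$ gives the modulation equation
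\begin{equation}\label{mod}
\mathsf M\ddot\xi=-\brk{k_\xi\phi_{tt},\chi_t\zeta^\xi}+\brk{\phi,[\cL_\xi,\chi_t]\zeta^\xi}+\brk{\cR,\chi_t\zeta^\xi},\qquad\mathsf M=\mathfrak M I+O(|\xi|+t^{2-n}).
\end{equation}
The commutator is $O(t^{-1-n})$ and is supported in $\{r\sim t\}$. Insert $t^2\p_t^2=(S-\Lambda)(S-\Lambda-1)$ and integrate by parts in $\Lambda$. For large $t$ this gives
\begin{equation}\label{mod2}
t^2\ddot\xi=\int_{r\le t/2}\Big(\sum_{i\le2}c_iS^i\phi+c_3t^2\cR\Big)r^{1-n}\,dV .
\end{equation}
The functions $c_i(t,y,\xi)$ are supported in $\{r\le t/2\}$ and are bounded together with their $\Gamma$ and $\p_\xi$ derivatives.

\section{Bootstrap assumptions and global existence}\label{S5}
The constants are chosen in the order $J,M,t_0,K_0,K,\eps_0^{-1}$, each large in terms of the earlier ones. Put $M_0=M-n-6$, $t_1=2t_0$, $R_1=R+2$ and $\eps_1=\eps^{2/3}$. In this section implicit constants do not depend on $K$.

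We use two kinds of small positive exponents, which may change from line to line. An exponent $\theta$ can be made arbitrarily small by increasing $M$, with $J$ and the number of derivatives in the estimate fixed. An exponent $\eta$ can be made arbitrarily small by increasing $J$ and then $M$. Only finitely many derivatives are used in each case.

\subsection{The initial interval and the bootstrap list}
Let $|b|\le K_0\eps$ and $|x_0|+|\ell|\ls K\eps$. Let $v_{\rm lin}$ and $v_c$ solve $\cP v=0$ with data $(\psi_0,\psi_1)$ and $(\varphi_c,\mu\varphi_c)$. By the standard local theory, $\cM_b$ exists for $|X^0|\le10t_0$. Passing to the frame \eqref{frame}, we find
\begin{equation}\label{init}
w=v_{\rm lin}+bv_c-(x_0+t\ell)\cdot\zeta+O(K^2\eps^2r^{2-n})\qquad(t_0\le t\le t_1).
\end{equation}
Each derivative of the error, up to order $M_0+2$, gains a factor $r^{-1}$. By finite speed of propagation, as long as the solution exists,
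\begin{equation}\label{ext}
U=Q(X')\qquad(r\ge t+R_1).
\end{equation}

Put $E_j=\|w/r\|_{L^2}+\sum_{|\beta|\le j}\|\p^\beta\p w\|_{L^2}$. Let $[\xi]_{j,T'}$ be the $H^j$ norm of $\xi$ as a function of $\log t$, for $T'\le t\le2T'$. On $[t_0,T]$, where $T\ge t_1$, we assume
\begin{equation}\label{BA}\tag{BA}
E_{M_0}\le\eps_1,\qquad\cX_0[\phi,\ddot\xi]\le\eps_1,\qquad[\xi]_{J,T'}\le\eps_1T'^{1/2},\qquad|\Up|\le\eps_1t^{-9/8}.
\end{equation}
On $[t_1,T]$ we also assume the trapping condition
\begin{equation}\label{trap}
|V|:=\max\{|(V_1,V_2)|,|V_3|\}\le1,\qquad V=\Big(\frac{t^{1/8}\xi}{8K\eps},\ \frac{t^{9/8}\dot\xi}{K\eps},\ \frac{t^J\p_t^Ja_+}\eps\Big).
\end{equation}

\begin{proposition}\label{improve}
Under these assumptions, \eqref{BA} holds with $CK\eps$ in place of $\eps_1$. Moreover,
\begin{equation}\label{forcing}
|\ddot\xi|\ls\eps t^{-17/8},\qquad|t^J\p_t^J\brk{\cN,\varphi}|\ls\eps_1^2 .
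\end{equation}
\end{proposition}

\subsection{Proof of Proposition~\ref{improve}}\

\step{Step 1: Ordinary derivatives cost $t^\theta$.} The coefficients of $\Gamma$ are $O(t)$ for $r\le2t$, and \eqref{ext} applies for $r\ge2t$. The derivatives of $\xi$ up to order $M_0$ are $O(E_{M_0})$. Hence $\cX_{M_0-J-2}[\phi,\ddot\xi]\ls\eps_1T'^{J+1}$ on $[t_0,T']$. Interpolate this with \eqref{BA}, using unit time slabs for the energy part. For fixed $k$ we get
\begin{equation}\label{Xk}
\cX_k[\phi,\ddot\xi]\ls\eps_1T'^\theta\qquad\text{on }[t_0,T'].
\end{equation}
The Sobolev inequalities in $\omega$ and in $r$ then give, for $|\alpha|\le J-n$,
\begin{equation}\label{sob}
|\p^\beta\Gamma^\alpha\phi|\ls\eps_1t^\theta r^{-1},\qquad|\p\p^\beta\Gamma^\alpha\phi|\ls\eps_1t^\theta r^{-m}.
\end{equation}
Interpolating the last bound in \eqref{BA} with the first, we also obtain
\begin{equation}\label{low}
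|\p^\beta\Up|\ls\eps_1t^\theta\min\{t^{-9/8},r^{-m}\},\qquad|\xi|\ls\eps_1t^{-1/8}.
\end{equation}

\step{Step 2: The nonlinearity.} Flow the spheres $\{t=T',\ s=\text{const}\}$ along $S$ up to $t=2T'$. The resulting sets $\cO\cong[0,\log2]\times\mathbb S^{n-1}$ foliate the slab $\{T'\le t\le2T'\}$. On each of them $t$ and $r$ are comparable to constants, and the fields $\Gamma$ generate the norm of $H^J(\cO)$. Let $\mathsf h$ be the $H^J(\cO)$ norm of $\p^{\le k+2}\phi$, viewed as a function on $\cat$. By \eqref{Xk} and \eqref{BA},
\[
\|\mathsf h\|_-+[\p_t^{\le k}\ddot\xi]_{J,T'}\ls\eps_1T'^{\theta-1/2},\qquad[\xi]_{J,T'}+[\dot\xi]_{J,T'}\ls\eps_1T'^{1/2}.
\]
Apply the Moser product and composition estimates on $\cO$ to $\p^{\le k}\cN$. In each term one factor, or one argument of the coefficient, is placed in $H^J$. The rest is bounded by \eqref{low}. Since $m\ge\frac32$, up to factors $t^\theta$ the multipliers are as follows:
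\begin{align*}
\text{of }\mathsf h:&\quad r^{2-2n}|\xi|+r^{1-n}(|\dot\xi|+|\ddot\xi|+|\Up|)+|\Up|^2\ls\eps_1t^{-1/8}r^{-9/4},\\
\text{of }[\xi]_J,\ [\dot\xi]_J:&\quad r^{1-n}(|\dot\xi|+|\ddot\xi|+|\Up|)+|\Up|^3\ls\eps_1t^{-9/8}r^{1-n}.
\end{align*}
The multiplier of $[\p_t^{\le k}\ddot\xi]_J$ is the second one plus $r^{-n}|\xi|$. Therefore
\[
\|\p^{\le k}\cN\|_{H^J(\cO)}\ls\eps_1t^{\theta-1/8}\big(r^{-9/4}\mathsf h+\eps_1t^{-1/2}r^{1-n}\big).
\]
The slab contributes $O(\eps_1^2T'^{\theta-1/8})$ to $\|\cN\|_{+,k}$. Summing over dyadic slabs gives
\begin{equation}\label{Nbound}
\|\cN\|_{+,k}\ls\eps_1^2 .
\end{equation}
Thus $\|\brk{\cN,\varphi}\|_k\ls\eps_1^2$, which implies the second bound in \eqref{forcing}.

\step{Step 3: The amplitudes $a_\pm$.} By \eqref{eqa},
\begin{equation}\label{V3}
\dot V_3=(\mu+J/t)V_3+\eps^{-1}t^J\p_t^J\brk{\cN,\varphi}.
\end{equation}
Integrating backward from $T$ gives $\|V_3\|_{L^2_t}\ls1$. Equation \eqref{eqa} expresses all lower and higher derivatives of $a_+$ through $\p_t^Ja_+$ and derivatives of $\brk{\cN,\varphi}$. Hence $\|a_+\|_k\ls\eps$. Forward integration gives $\|a_-\|_k\ls\eps$. So $\|\brk{\phi,\varphi}\|_k\ls\eps$.

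\step{Step 4: The norm $\cX_0$.} Let $g$ be $Q(X')-Q(x+x_0+t\ell)$ times a smooth function of $r/t$ which vanishes for $r\le2t$ and equals $1$ for $r\ge3t$. Then $|\p^\beta g|\ls|\ell|^2r^{2-n-|\beta|}$. It follows that $\cX_0[g,0]+\|\cP g\|_{+,k}\ls|\ell|^2\le\eps$.

Let $\vartheta(t)$ vanish near $t_0$ and for $t\le t_0$, and equal $1$ for $t\ge t_1$. On $[t_0,t_1]$, \eqref{init} and \eqref{ext} give $\xi+x_0+t\ell=O(\eps)$ and $\phi-g=O(\eps r^{1-n})$, with the same bounds after applying $\p^\beta\Gamma^\alpha$. We apply Proposition~\ref{ILED} to $v=\vartheta(\phi-g)$ and $c=\vartheta\ddot\xi$. With Steps 2 and 3, this gives
\begin{equation}\label{X0}
\cX_0[\phi,\ddot\xi]\ls\eps .
\end{equation}

\step{Step 5: The parameter $\xi$.} We have $\|r^{9/4-n}\|_{L^2(r\le t)}\ls t^{1/4}$. So \eqref{X0} implies
\[
\int_{r\le T'}\|\phi\|_{H^J(\cO)}\,r^{1-n}\,dV\ls\eps T'^{-1/4}.
\]
Moreover $|\cR|\ls\eps_1^2t^{\theta-9/4}r^{-m}$. By the Sobolev inequality on $\cO$, \eqref{mod2} now gives the first bound in \eqref{forcing}.

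Next we differentiate \eqref{mod2}, using $t\p_t\int f\,dV=\int(S+\operatorname{div}\Lambda)f\,dV$. Undifferentiated $\xi$ enters $\cR$ only through its coefficients. The Moser estimate therefore gives
\[
\|c_3\cR\|_{H^{J-2}(\cO)}\ls\eps_1t^{\theta-9/8}r^{-m}\big(\mathsf h+t^{-1}[\xi]_{J,T'}\big).
\]
Thus $[t^2\ddot\xi]_{J-2,T'}\ls\eps T'^{-1/4}(1+[\xi]_{J,T'})+\eps_1^2T'^{\theta+3/8}$. Together with \eqref{trap}, this proves $[\xi]_{J,T'}\ls K\eps T'^{1/2}$. Interpolation with $|\xi|\ls K\eps t^{-1/8}$ yields
\begin{equation}\label{xiconormal}
|(t\p_t)^j\xi|\ls K\eps\qquad(j\le J/6).
\end{equation}

\step{Step 6: The top order energy.} Put $f=\p_t(w,\p w)$, so that $|f|\ls\eps_1t^{-9/8}$. For $1\le j\le M_0$, the function $\p_t^jw$ solves the equation linearized at $w$, with a source. The source is a sum of products of at least two derivatives of $f$, of total order at most $j-1$, with bounded coefficients. By the Gagliardo--Nirenberg inequality, its $L^2$ norm on a unit time slab is $O(\eps_1^2t^{-9/8})$.

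The linearized equation comes from the quadratic Lagrangian $\frac12\mathscr L''(y,w,\p w)$. Its canonical energy $\mathcal H_j$ therefore changes only through the source and through $\p_t\mathscr L''=O(|f|)$. Since $t^{-9/8}$ is integrable, $|\mathcal H_j|\ls K^2\eps^2+\eps_1^3$. Also $\|\p\p_t^jw\|_{L^2}^2\ls|\mathcal H_j|+E_{j-1}^2$.

The derivatives of $\cP w$ of order less than $M_0$ are $O(\eps_1^2)$ in $L^2$. Elliptic estimates thus trade pairs of spatial derivatives for pairs of time derivatives, and give $E_j\ls K\eps+E_{j-1}$. By \eqref{X0}, \eqref{trap} and Hardy's inequality, $E_0\ls K\eps$. Hence $E_{M_0}\ls K\eps$.

We may now repeat Step 1, so \eqref{sob} holds with $K\eps$ in place of $\eps_1$. By \eqref{xiconormal} it holds for $w$ as well, when $|\alpha|+|\beta|<J/6$. Before the last step we need regularity under $\Lambda$ and $t\p_t$ separately.

\begin{lemma}\label{conormal}
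Fix $j,\alpha,\beta$. If $J$ and then $M$ are large, there is $C=C(j,\alpha,\beta)$ such that for $u\ge1$,
\[
|\Lambda^j\p^\beta\Gamma^\alpha w|+|\Lambda^j\p^\beta\Gamma^\alpha\phi|\ls K\eps t^\theta r^{-1}(t/u)^C .
\]
\end{lemma}
\begin{proof}
By \eqref{xiconormal} it is enough to treat $w$, and by \eqref{sob} we may assume $j\ge1$ and $r\ge10$. Call a quantity \emph{controlled} if it obeys the asserted bound. For $v=\p^\beta\Gamma^\alpha w$,
\[
-r^2\Box v=\Lambda^2v+(n-2)\Lambda v+\Delta_\omega v-\frac{r^2}{t^2}(S-\Lambda)(S-\Lambda-1)v .
\]
Solving for $\Lambda^2v$, we get
\begin{equation}\label{KSid}
\Lambda(\Lambda v-c_1Sv-c_2v)=\sum_{|\alpha'|\le2}c_{\alpha'}\Gamma^{\alpha'}v+c_3r^2\Box v .
\end{equation}
The coefficients are polynomials in $r/t$ and $(1-r^2/t^2)^{-1}$. By \eqref{ends}, each term of $\Box v$ contains at least three factors which are derivatives of $Q$ or $w$, and at least one of them comes from $w$. So the right side of \eqref{KSid} is controlled.

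Consider the interval $[\log r-1,\log r]$ at fixed $(t,\omega)$. On it, the function $\Lambda v-c_1Sv-c_2v$ has controlled derivative and controlled mean. This proves the case $j=1$. Applying powers of $\Lambda$ to \eqref{KSid} proves the remaining cases by induction.
\end{proof}

\step{Step 7: The bound for $\Up$.} For $r\ge t/2$ we use \eqref{sob}. In $\{r\le t/2\}$, by \eqref{X0}, the root mean square of $\phi$ over a dyadic box in $(t,r)$ is $O(\eps t^{-1/2}r^{-3/4})$. Since $t\p_t=S-\Lambda$, interpolation with Lemma~\ref{conormal} gives
\[
|\phi|+t^2|\phi_{tt}|\ls K\eps t^{\eta-1/2}r^{-3/4}.
\]
Moreover $\cL\phi=\phi_{tt}+\ddot\xi\cdot\zeta-\cN$, where
\begin{equation}\label{Npt}
|\cN|\ls\eps_1^2t^{-5/4}r^{-9/4}.
\end{equation}
Lemma~\ref{elliptic} with $\varrho=t/2$ gives $|\phi|\ls K\eps t^{\eta-5/4}$. By interpolation the same bound holds for $\p\phi$ and $\p^2\phi$. With \eqref{trap} and \eqref{forcing}, we conclude that $|\Up|\ls K\eps t^{-9/8}$. This proves Proposition~\ref{improve}.\qed

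\subsection{The shooting argument}
By \eqref{init},
\[
(V_1,V_2)(t_1)=\frac{A(x_0,\ell)}{K\eps}+O(K^{-1}),\qquad V_3(t_1)=\frac{cb}\eps+O(1).
\]
Here $A$ is an invertible linear map, $c>0$, and the last error does not depend on $K_0$ or $K$. Let $\mathcal B=\{|A(x_0,\ell)|\le2K\eps,\ |b|\le K_0\eps\}$. For $K_0$ and then $K$ large, $|V(t_1)|>1$ on $\p\mathcal B$, and $V(t_1)/|V(t_1)|$ has degree $\pm1$ there.

By Proposition~\ref{improve} and continuity, the solution exists and obeys \eqref{BA} as long as \eqref{trap} holds. If $|(V_1,V_2)|=1$ during this time, then \eqref{forcing} gives
\[
\tfrac t2\tfrac d{dt}|(V_1,V_2)|^2=\tfrac18|V_1|^2+\tfrac18V_1\cdot V_2+\tfrac98|V_2|^2+O(K^{-1})>0 .
\]
If $|V_3|=1$, then $\frac d{dt}|V_3|>0$ by \eqref{V3}.

Suppose that for every parameter in $\mathcal B$ there is a first time $T\ge t_1$ with $|V(T)|\ge1$. By the transversality just proved, $T$ is continuous on $\mathcal B$. Then $V(T)/|V(T)|$ extends a map of nonzero degree from $\p\mathcal B$ to $\mathcal B$, which is impossible.

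We may therefore fix $(x_0,\ell,b)$ for which the solution is global and Proposition~\ref{improve} holds on $[t_0,\infty)$. The part of $\cM_b$ between $X^0=0$ and $t=t_0$ is covered by the local solution and by \eqref{ext}. From now on $K$ is absorbed in the constants, and all bounds above hold with $\eps$ in place of $\eps_1$.

\section{Late time tails}\label{S6}
\subsection{From weak to pointwise asymptotics}
A \emph{profile of order $\lambda$} is a solution of $\Box\Psi=0$ in $\{t-|x|\ge1\}$ such that, for all $\alpha$ and $\beta$,
\[
|\p^\beta\Gamma^\alpha\Psi|\ls\eps t^{-m}u^{m-\lambda-|\beta|}.
\]
For $\rho\in C_c^\infty(\{|\bx|<3\})$ and $T\ge1$, put $\rho_T=T^{-n-1}\rho(\cdot/T)$. We call $\rho_T$ \emph{admissible} if it is supported in $\{t>t_1,\ r>5,\ u>1\}$ and $\|\rho\|_{C^{k_0}}\le1$. Here $k_0=k_0(n)$ is a large fixed integer.

\begin{proposition}\label{upgrade}
Let $p,p'$ be any exponents with $2\le p<p'\le p+1$ and $p>m$. Let $\Psi_\pm$ and $\Psi'_\pm$ be profiles of orders $p$ and $p'$. Suppose that for some $\delta\in(0,1)$, on each end and for all admissible $\rho_T$,
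\begin{equation}\label{weak}
\Big|\int(w-\Psi_\pm-\Psi_\pm')\rho_T\,d\bx\Big|\ls\eps T^{-p'-\delta}.
\end{equation}
If $J$ and $M$ are large in terms of $n,p,p',\delta$, then \eqref{decay}, \eqref{tail} and \eqref{force} hold. Moreover $|\Up|\ls\eps t^{-p}$ for $r\le t/2$.
\end{proposition}
\begin{proof}
\step{Step 1: The intermediate zone.} Put $v=w-\Psi_\pm-\Psi'_\pm$ and $d=\min\{r,u\}$. Take a point with $d\ge10$ and $t\ge2t_1$, and rescale the ball of radius $d/10$ about it to unit size. By \eqref{weak}, the norm of $v$ on this ball in a fixed negative Sobolev space is $O(\eps t^{-p'-\delta}(t/d)^{n+1+k_0})$. By Lemma~\ref{conormal}, its $H^k$ norm is $O(\eps(t/d)^{C_k})$. Interpolating with $k=k(n,p',\delta)$ large, we obtain
\begin{equation}\label{mid}
|v|\ls\eps t^{-p'-\delta/2}(t/d)^{C_0}.
\end{equation}
Here $C_0\ge n$ depends only on $n,p',\delta$. After increasing $C_0$, \eqref{mid} holds in all of $\{u\ge1\}$, since $|v|\ls\eps$ when $d$ or $t$ is bounded.

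\step{Step 2: The near zone $r\le t/2$.} Put $\Theta=\sum_\pm Y_\pm\Psi_\pm(t,x)$ and $e=\phi-\Theta$. Expand $\Psi_\pm$ to first order at $x=0$, and use $\cL Y_\pm=0$, $\Box\Psi_\pm=0$ and the asymptotics of $Y_\pm$. This gives
\begin{equation}\label{PTheta}
-\cP\Theta=\sum_\pm\nabla\Psi_\pm(t,0)\cdot\cL(Y_\pm x)+O(\eps t^{-p-2}r^{2-n}),\qquad\cL(Y_\pm x)\in\cS^{1-n}.
\end{equation}
In particular $|\cP\Theta|\ls\eps t^{-p-1}r^{1-n}$. Since $Y_\pm$ is radial, $\brk{e,Z}=O(\eps t^{-p-1})$.

Suppose that $|e|\ls\eps t^{-\lambda}$ in the near zone, where $\frac98\le\lambda\le p'$. This is true for $\lambda=\frac98$, by Step 7 above. Interpolation with Lemma~\ref{conormal} gives
\[
|\p^{\le2}\phi|+t^2|\phi_{tt}|\ls\eps t^{-\lambda'},\qquad\lambda'=\min\{\lambda-\eta,p\}>1 .
\]
Then \eqref{mod} gives $|\ddot\xi|\ls\eps t^{-\lambda'-1}+\eps t^{-9/8}|\dot\xi|$. Since $\xi,\dot\xi\to0$, we can integrate from infinity and absorb the last term:
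\begin{equation}\label{xiiter}
|\xi|+t|\dot\xi|+t^2|\ddot\xi|\ls\eps t^{1-\lambda'}.
\end{equation}

On the half $\{\pm s\ge0\}$ we have $e-\Psi'_\pm=v-q_\xi+O(\eps t^{-p}r^{2-n})$. By \eqref{mid} and \eqref{xiiter}, and since $\lambda'+n-2\ge\lambda+1$, this is $O(\eps t^{-\lambda-\delta/2}(t/r)^{C_0})$. It is also $O(\eps t^{-\lambda})$. Take a geometric mean of the two bounds. Then interpolate with Lemma~\ref{conormal} in the variable $\log t$, at fixed $y$. With $\delta_1=\delta/(4C_0)$, the result is
\begin{equation}\label{ett}
|e|+t^2|e_{tt}|\ls\eps t^{-\lambda-\delta_1}\,\frac tr+\eps t^{-p'} .
\end{equation}

Now $\cL e=e_{tt}+\ddot\xi\cdot\zeta+\cP\Theta-\cN$. We have $|\Up|\ls\eps t^{-\lambda'}$, and we bound one factor of the cubic term by \eqref{low}. This gives $\int_{r\le t/2}r\sup_\omega|\cN|\,ds\ls\eps t^{1-2\lambda'}$. Lemma~\ref{elliptic} with $\varrho=t/2$ then yields
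\[
|e|\ls\eps\big(t^{-\lambda-\delta_1}+t^{-p'}+t^{-\lambda'-1}+t^{1-2\lambda'}\big).
\]
If $\lambda'=p$, the last two terms are at most $t^{-p'}$, because $p\ge2$. Otherwise they are at most $t^{-\lambda-1/10}$. So $\lambda$ increases by a fixed amount at each repetition, until $\lambda=p'$. At that point $\lambda'=p$. This proves \eqref{decay} and \eqref{tail} in the near zone, and the bound for $\Up$.

\step{Step 3: The acceleration.} Replace $\mathsf M,k_\xi,\zeta^\xi,\cL_\xi$ in \eqref{mod} by $\mathfrak M,1,\zeta,\cL$. As $|\xi|\ls t^{-1}$, the error is $O(\eps t^{-p-2})$. The term with $\cR$ is $O(\eps t^{-2p})$. By \eqref{ett} with $\lambda=p'$, the contribution of $e$ is $O(\eps t^{-p'-1})$. Hence
\[
\mathfrak M\ddot\xi=-\brk{\cP\Theta,\chi_t\zeta}+O(\eps t^{-p'-1}).
\]
By Green's formula, in which only the end $\pm$ contributes,
\[
\brk{\cL(Y_\pm x_i),\zeta_j}=\lim_{\varrho\to\infty}\int_{|x|=\varrho}(\zeta_j\p_rx_i-x_i\p_r\zeta_j)=\sigma\delta_{ij}.
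\]
Now \eqref{force} follows from \eqref{PTheta}, since $\sigma/\mathfrak M=n/(2z_\infty)$.

\step{Step 4: The wave zone $r\ge t/2$.} Let $(f,\lambda,u_1)$ be either $(w,p,-R_1)$ or $(v,p',2)$, and work in $\{r\ge t/2,\ u\ge u_1\}$. Let $g=r^m\p^\beta\Gamma^\alpha f$, and let $g_k$ be the largest $|g|$ with $|\alpha|+|\beta|\le k$. Interpolate \eqref{mid} with \eqref{sob} along the flows of $\p$ and $\Gamma$. For any fixed $k$, and $J,M$ large, this gives
\begin{equation}\label{wave}
g_k\ls\eps\brk u^{m-\lambda}(t/\brk u)^C,
\end{equation}
with a non-integer $C$ that does not depend on $k$. On $\{r=t/2\}$, interpolation with Lemma~\ref{conormal} also gives $|\p g|\ls\eps t^{m-\lambda-1}$. By \eqref{ends}, \eqref{sob} and the bounds for derivatives of profiles,
\begin{equation}\label{transport}
|(\p_t-\p_r)(\p_t+\p_r)g|\ls t^{-2}\big(g_{k+2}+\eps\brk u^{m-\lambda}\big).
\end{equation}
Integrate along outgoing rays, starting from $\{r=t/2\}$ or $\{t=t_0\}$. This bounds $(\p_t-\p_r)g$ by $\eps\brk u^{m-\lambda-1}(t/\brk u)^{C'}$, where $C'=\max\{C-1,0\}$. Then integrate along incoming rays from $\{r=t/2\}$, using $\lambda>m$. We recover \eqref{wave} with $C'$ in place of $C$, at the cost of two derivatives. After finitely many repetitions \eqref{wave} holds with $C=0$, for $k\le10$ say.

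In this zone $q_\xi=O(\eps t^{-p-2})$ and $\Theta=\Psi_\pm+O(t^{-2}(|\Psi_+|+|\Psi_-|))$. So \eqref{decay} and \eqref{tail} follow.
\end{proof}

\subsection{A duality formula}
Fix an end. Let $\chi(x)$ be radial, equal to $0$ for $|x|\le3$ and to $1$ for $|x|\ge4$. Put $Q_0=\chi Q$ and $f_0=-\Delta Q_0$. Then $f_0$ is radial, $f_0\in\cS^{2-3n}$ by \eqref{ends}, and $\int f_0\,dx=\sigma$. Set $\xi=0$ for $t<t_0$, and define on $\R^{1+n}$
\[
\hat U=\vartheta(t)\chi(x-\xi(t))U+(1-\vartheta(t))Q_0(X').
\]
Write
\[
\Box\hat U=1_{X^0<0}f_0(X')+1_{t>0}f_0(x-\xi(t))+f_1+f_2,\qquad f_2=(1_{t<0}-1_{X^0<0})f_0(X').
\]
The term $f_2$ is supported in a wedge $|t|\ls\eps|x|$, and $f_1$ is supported in $\{t\ge0\}$. By \eqref{init}, \eqref{ext} and \eqref{ends},
\begin{equation}\label{f1}
|f_1|\ls\eps\brk\bx^{2-3n}\quad(t\le t_1\text{ or }u\le-R_1),\qquad|f_1|\ls(r^{1-n}+|\Up|)^2|\Up|\quad(t\ge t_1).
\end{equation}
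Since $\Up$ is bounded in $L^2$, we get $\|f_1(t)\|_{L^1}\ls\eps\brk t^{-9/8}$. Hence $\int\brk\bx^{1/9}|f_1+f_2|\,d\bx\ls\eps$.

The forward fundamental solution of $\Box$ is $G=\frac12\pi^{-m}\chi_+^{-m}(t^2-|x|^2)$ for $t>0$, where $\chi_+^a(\cdot)=(\cdot)_+^a/\Gamma(a+1)$; see \cite[Section 6.2]{Ho}. Inside the cone $\sigma G=c_n\varsigma^{-2m}$, where $c_n=0$ for odd $n$. The time integral of $G$ is the Newtonian kernel, so $Q_0=G*f_0$. By Lorentz invariance, $Q_0(X')=G*(f_0(X'))$. As $\hat U-Q_0(X')$ vanishes for $t<t_0$, we conclude that $\hat U=G*\Box\hat U$.

Let $\rho_T$ be admissible, and let $W$ solve $\Box W=\rho$ with $W=0$ for large $t$. The dispersive estimate gives $|\p^{\le3n+2}W|\ls\brk t^{-m}$. The function $\tilde W(\bx)=W(T^{-1}\Pi^{-1}(T\bx))-W(\bx)$ solves the same problem with a source of size $O(\eps)$. So it obeys the same bounds with an extra factor $\eps$. Since $w=\hat U-Q_0$ on the support of $\rho_T$,
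\begin{equation}\label{dual}
\int w\rho_T\,d\bx=T^{1-n}(I_1+I_2+I_3),
\end{equation}
where
\begin{gather*}
I_1=\int_{t<0}f_0(x)\tilde W\Big(\frac\bx T\Big)d\bx,\qquad I_2=\int_{t>0}f_0(x)\Big[W\Big(\frac tT,\frac{x+\xi}T\Big)-W\Big(\frac\bx T\Big)\Big]d\bx,\\
I_3=\int(f_1+f_2)\,W\Big(\frac\bx T\Big)d\bx .
\end{gather*}
The first moments of $f_0$ vanish and $m>1$. Taylor expansion in $x$ thus gives
\[
I_1=\sigma\int_{-\infty}^0\tilde W(t/T,0)\,dt+O(\eps T^{-1}).
\]
Next, $|I_2|\ls T^{-1}\int_0^{3T}|\xi|\,dt\ls\eps T^{-1/8}$. Finally, $I_3=c_\pm W(0)+O(\eps T^{-1/9})$, with $c_\pm=\int(f_1+f_2)=O(\eps)$.

Inside the cone, put $H(t,x)=\sigma\int_t^\infty G(t',x)\,dt'=c_n\int_0^\infty(\varsigma^2+2\varrho t+\varrho^2)^{-m}d\varrho$. We have shown that
\begin{equation}\label{weak1}
\Big|\int\big(w-H\circ\Pi+H-c_\pm G\big)\rho_T\,d\bx\Big|\ls\eps T^{1-n-1/9}.
\end{equation}

\subsection{Proof of Theorem~\ref{main}(a),(b) for even $n$}
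Let $\Pi_0$ be the linear part of $\Pi$. Then $\Psi_\pm=H\circ\Pi_0-H$ is the function \eqref{even}. Put $\Psi'_\pm=H\circ\Pi-H\circ\Pi_0+c_\pm G$.

The quadratic expressions in \eqref{even} are comparable to $(t+\varrho)(u+\varrho)$. Applying $\Gamma$ preserves this bound, and applying $\p$ gains a factor $(u+\varrho)^{-1}$. Also $|X^0-t|\ls\eps t$. By the mean value theorem,
\[
|\Psi_\pm|\ls\eps\int_0^\infty\frac{t\varrho\,d\varrho}{((t+\varrho)(u+\varrho))^{m+1}}\ls\eps t^{-m}u^{1-m},\qquad|\Psi'_\pm|\ls\eps t^{-m}u^{-m},
\]
and the derivatives are estimated in the same way. So these are profiles of orders $n-2$ and $n-1$. By \eqref{weak1}, Proposition~\ref{upgrade} applies with $\delta=\frac19$.\qed

\subsection{Proof of Theorem~\ref{main}(a),(b) for odd $n$}\label{Sodd}
Now $m\ge2$ is an integer, and $H$ and $G$ vanish inside the cone. By \eqref{weak1}, Proposition~\ref{upgrade} applies with zero profiles and the exponents $p_1=n-1+\frac1{11}$ and $p_1'=n-1+\frac1{10}$. We use its conclusions to evaluate \eqref{dual} more precisely.

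\step{Step 1: The radiation field.} Work in the wave zone, with $u\ge-R_1$. Put $L=\p_t+\p_r$. Write $O_*$ for a bound that persists under two applications of $rL$, $\p_t$ or $\Omega$.

Let $g=r^m\p_t^j\Gamma^\alpha w$ with $j+|\alpha|\le5$. By \eqref{wave} with $C=0$, we have $|g|\ls\eps\brk u^{-2}$. Integrating \eqref{transport} along incoming rays gives $|Lg|\ls\eps t^{-2}\brk u^{-1}$. Since $rL=S-u\p_t$, and $S$ and $\p_t$ commute with $rL$, we also have $|(rL)^2(r^mw)|\ls\eps/r$. So $\Phi=\Phi_\pm$ exists and
\begin{equation}\label{rad}
r^mw=\Phi+O_*(\eps/r),\qquad\Phi=O_*(\eps\brk u^{-2}),\qquad r^mQ=O_*(1/r).
\end{equation}
By \eqref{ext}, $\Phi=0$ for $u\le-R_1$.

In the coordinates $(u,r,\omega)$,
\[
B(f,g)=-f_ug_r-f_rg_u+f_rg_r+r^{-2}\nabla_\omega f\cdot\nabla_\omega g .
\]
Insert \eqref{rad} into \eqref{ends} and subtract the equation for $Q$. Every remaining term contains $w$, and we find
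\begin{gather*}
\Box w=r^{-3m-2}\big(\mathcal F(u,\omega)+O(\eps r^{-1}\brk u^{-2})\big),\\
\mathcal F=-m(2m+1)\Phi\Phi_u^2-m^2\Phi(\Phi\Phi_u)_u .
\end{gather*}
Here $|\mathcal F|\ls\eps\brk u^{-6}$, and $A(\omega):=\int\mathcal F\,du=-m(m+1)\int\Phi\Phi_u^2\,du$.

\step{Step 2: The weak limit.} By the strong Huygens principle, $W$ and $\tilde W$ vanish in $\{t\le-|x|\}$. In particular they vanish to infinite order at the origin. So $W$, $\p W$ and $\eps^{-1}\tilde W$ are $O(\min\{1,|\bx|\}^{3n})$.

It follows that $I_1=O(\eps T^{3-2n})$. The same bound holds for the parts of $I_3$ coming from $f_2$ and from the first region in \eqref{f1}. Next, $|\xi|\ls\eps t^{1-p_1}$ and $\|f_1(t)\|_{L^1(r\le t/2)}\ls\eps t^{-p_1}$. So $I_2$ and the near zone part of $I_3$ are $O(\eps T^{1-p_1})$. Since $2n-3\ge p$ for $n\ge5$, all these terms contribute $O(\eps T^{-p-1/11})$ to \eqref{dual}.

In the wave zone $f_1=\Box w+O(\eps r^{1-3n})$. We use Step 1, replace $W(\bx/T)$ by $W(r/T,r\omega/T)$, and extend the integration to all $u$ and all $r>0$. Each operation changes $I_3$ by $O(\eps T^{-m-2})$. As $p=3m+1$, we obtain
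\[
\int w\rho_T\,d\bx=\int\Psi\rho_T\,d\bx+O(\eps T^{-p-1/11}),\qquad\Psi(\bx)=\iint A(\omega)\varrho^{-m-2}G(t-\varrho,x-\varrho\omega)\,d\varrho\,d\omega .
\]
In the last integral $G=\frac12\pi^{-m}\delta^{(m-1)}\big(\varsigma^2-2\varrho(t-x\cdot\omega)\big)$. For $\lambda,k>0$,
\[
\int_0^\infty\delta^{(m-1)}(\lambda-2\varrho k)\varrho^{-m-2}d\varrho=\p_\lambda^{m-1}\frac{(2k)^{m+1}}{\lambda^{m+2}}=(-1)^{m-1}\frac{(2m)!}{(m+1)!}\,\frac{(2k)^{m+1}}{\lambda^{n}}.
\]
So $\Psi$ is the function \eqref{odd}. It is a free wave, because $\varsigma^{-2n}(t-x\cdot\omega)^{m+1}$ is the Kelvin transform of a plane wave. Its explicit form shows that it is a profile of order $p$. We apply Proposition~\ref{upgrade} again, with $\Psi'_\pm=0$ and $p'=p+\frac1{12}$.\qed

\section{Optimality and uniqueness}\label{S7}
\begin{proof}[Proof of Theorem~\ref{main}(c)]
By \eqref{eqN} and \eqref{Npt}, the quantity $\brk{\phi_t,\zeta}+\mathfrak M\dot\xi$ has derivative $O(\eps^2t^{-5/4})$. It tends to $0$, because $\phi_t$ is bounded in $L^2$ and tends to $0$ uniformly. By \eqref{init}, its value at $t_0$ is $\brk{\psi_1,\zeta}-\mathfrak M\ell+O(\eps^2)$. This proves the formula for $\ell$.

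For even $n$, \eqref{even} vanishes if $\ell=0$. If $\ell\neq0$, then
\[
\nabla\Psi_\pm(t,0)=-(n-1)c_n\gamma\,\ell\,t^{1-n}\int_0^\infty\varrho\,(1+2\gamma\varrho+\varrho^2)^{-m-1}d\varrho\ne0 .
\]

For odd $n$, by \eqref{odd} it suffices to find data with $\sum_\pm\mathcal I(\Phi_\pm)\ne0$, where $\mathcal I(\Phi)=\iint\omega_1\Phi\Phi_u^2\,du\,d\omega$. Let $\mathcal V$ be the space of solutions of $\cP v=0$ which are even in $s$ and whose Cauchy data lie in $C_c^\infty$ and are orthogonal to $\varphi$ and $\zeta$.

Apply the theorem to the data of $\eps v$, where $v\in\mathcal V$, and let $\eps\to0$. Along a subsequence, $(x_0,\ell,b)/\eps\to(\bar x,0,\bar b)$. By Cauchy stability, $w/\eps\to v+\bar bv_c-\bar x\cdot\zeta$ locally in $C^2$. Since $\brk{w,\varphi}=O(\eps)$ for all time, $\bar b=0$. The bounds \eqref{rad} are uniform in $\eps$. So $v$ has a radiation field $\Phi[v]$, the same on both ends, and $\eps^{-3}\mathcal I(\Phi_\pm)\to\mathcal I(\Phi[v])$.

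If $\Phi[v]=0$, then \eqref{rad} and the near zone bounds show that the energy of $v-\bar x\cdot\zeta$ tends to $0$. This energy equals the conserved quantity $\|v_t\|_{L^2}^2-\brk{\cL v,v}$, which is positive unless $v=0$. Hence there are $v_0,v_1\in\mathcal V$ with nonzero radiation fields of the form $g_0(u)$ and $g_1(u)\omega_1$.

The functions $g_i\in H^1(\R)$ vanish on a half-line, so their Fourier transforms are nonzero almost everywhere. Therefore $\{k*g_i:k\in C_c^\infty(\R)\}$ is dense in $H^1(\R)$. Convolution with $k$ in time preserves $\mathcal V$ and acts on radiation fields by convolution. The functional $(g_0,g_1)\mapsto\mathcal I(g_0+g_1\omega_1)$ is continuous on $H^1\times H^1$. At $(g,g)$ it equals $\int gg'^2\,du\int(3\omega_1^2+\omega_1^4)\,d\omega$, so it is not identically zero. Thus $\mathcal I(\Phi[v])\ne0$ for some $v\in\mathcal V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(d)]
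Write $\cM_{b'}$ as the graph of $w+v$ in the final frame of $\cM_b$. Then $v$ has compact support at each time. Put
\[
e_j=\sum_{|\beta|\le j+1}\|\p^\beta v\|_{L^2},\qquad k=n+2,\qquad D=|\brk{v_t+\mu v,\varphi}| .
\]
At $t_0$, the local theory gives $e_k\ls|b-b'|\ls D$. Let $A$ be large and then $\eta_0$ small. Assume that $e_k\le AD$ and $D\le\eta_0$ on $[t_0,t]$, and put $\upsilon=\eps+A\eta_0$.

Subtracting the two equations gives $\|\cP v\|_{L^2}\ls\upsilon e_k$. Hence $\dot D\ge\mu D/2$. On $\varphi^\perp$ the linear flow grows at most linearly in $H^1\times L^2$. Duhamel's formula and the growth of $D$ therefore give, with a fixed sign,
\begin{equation}\label{cone}
\Big\|(v,v_t)\mp\frac D{2\mu}(\varphi,\mu\varphi)\Big\|_{H^1\times L^2}\ls t|b-b'|+\upsilon AD .
\end{equation}
For $1\le j\le k$, the function $\p_t^jv$ solves the equation linearized at $w+v$. Its source is $O(\upsilon e_k)$ in $L^2$, because $w$ is $O(\eps)$ in a higher norm. As in Step 6 of Section~\ref{S5},
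\[
e_k^2\ls|b-b'|^2+e_0^2+\upsilon\int_{t_0}^te_k^2\,dt'\ls(1+\upsilon A^2)D^2 .
\]
This improves $e_k\le AD$. So $D$ reaches $\eta_0$ at a time $t_*\ls\log(1/|b-b'|)$.

For $\eps_0$ small, the right side of \eqref{cone} at $t_*$ is $O(\eta_0^2)$. Interpolation with $e_k\ls\eta_0$ gives $w+v=\pm\frac{\eta_0}{2\mu}\varphi+o(\eta_0)$, uniformly for $|t-t_*|\ls\eps$. At $s=0$ the field $N$ is horizontal and radial. So the waist at $X^0=\gamma t_*$ is $o(\eta_0)$-close to a sphere of radius $1\pm c\eta_0$, with $c>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Write the curve $x=\xi(t)$ as $X'=\Xi(X^0)$, and let $t_\tau$ be the value of $t$ on it where $X^0=\tau$. By \eqref{frame},
\[
\Xi(\tau)=x_0+\tau\ell+\big(I+(\gamma^{-1}-1)P_\ell\big)\xi(t_\tau),\qquad\tau=\gamma\big(t_\tau+\ell\cdot\xi(t_\tau)\big).
\]
Thus $|\ddot\Xi|\ls\eps\tau^{-3}$. By \eqref{n4}, $\Xi=x_0+\tau\ell+c\ell/\tau+O(\eps\tau^{-2})$ with $c>0$.

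Let $\hat\xi$ be $\Xi$, cut off to vanish for $\tau\le t_1$, and let $\hat\ell=\dot{\hat\xi}$. For bounded $\tau$ we have $\psi=O(\eps)$. For large $\tau$, the catenoid $\cC_\tau$ has center $\xi(t_\tau)$ at time $t_\tau$ and velocity $\dot\xi(t_\tau)$ in the final frame. On $\Sigma_\tau$ we have $u=t_\tau+O(1)$, so $|t-t_\tau|\ls r$. There the center of $\cC_\tau$ differs from $\xi(t)$ by $O(\eps\tau^{-2}r)$. Hence its graph function differs from $q_{\xi(t)}$ by $O(\eps\tau^{-2})$. Also $|\phi|\ls\eps\tau^{-2}$, by \eqref{decay}. The hypersurfaces $\cM_b$ and $\cC_\tau$ are $C^1$-close, so heights measured along uniformly transversal fields are comparable. This proves the upper bounds.

Now let $\ell\ne0$, and let $(\hat\xi,\hat\ell)$ be any parameters obeying \eqref{Tang}. The waist of $\cC_\tau$ at time $\tau$ is an ellipsoid centered at $\hat\xi(\tau)$. It lies within $O(\tau^{-2+\kappa})$ of the waist of $\cM_b$. Comparing with the choice above gives $\hat\xi=\Xi+O(\tau^{-2+\kappa})$. By \eqref{Tang}, it follows that $\hat\ell\to\ell$.

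If $\dot\wp=o(\tau^{-3})$, then $\hat\xi$ is affine up to an error $o(\tau^{-1})$. This contradicts the expansion of $\Xi$. Finally, consider a point of $\Sigma_\tau$ with $x=t\ell/(2|\ell|)$. There $t\sim\tau$, and the graph function of $\cC_\tau$ is $o(\tau^{-2})$. On the other hand, $X^0-t\ge|\ell|t/2$. So \eqref{tail} and \eqref{n4} give $w\gtrsim|\ell|\tau^{-2}$ for large $\tau$. This proves the lower bound for $\psi$.
\end{proof}

\end{document}
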